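\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}

\begin{document}

\title{\textbf{The section conjecture over $p$-adic local domains of dimension 2 and over function fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}
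\maketitle

\section*{Introduction}

Stated by Grothendieck in his 1983 letter to Faltings, the section conjecture concerns a projective curve of genus at least 2 over a finitely generated field of characteristic 0. It predicts that the rational points of the curve correspond to the splittings of its fundamental exact sequence. The local version has proved more tractable. Koenigsmann settled the birational variant over $p$-adic fields \cite{Koe}, Pop and Stix attached a valuation to every $p$-adic section \cite{PS}, and the $p$-adic conjecture itself was recently proved in the preprint \cite{OAI}. Less is known over fields of higher dimension. Mochizuki's theorem \cite{Moc} covers those sections of a constant curve over a $p$-adic function field which have open image. Hain \cite{Hai} and Li, Litt, Salter and Srinivasan \cite{LLSS} studied generic curves, which have no section at all. Sa\"idi \cite{Sai} and Bresciani \cite{Bre} deduced many cases over finitely generated fields from the conjecture over number fields, which is open.

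Let $K$ be the fraction field of $\Z_p[[y]]$, or a finite extension of it. The aim of this article is to prove the section conjecture over $K$. The closed points of $\Spec\Z_p[[y]][1/p]$ have $p$-adic residue fields, so by \cite{OAI} a section over $K$ should single out one point in almost every fibre. The difficulty is to show that these points come from a single $K$-point. We first show that they vary analytically near each fibre. Since the base is totally disconnected, this says little globally. We then use a differential equation to extend the local branches, and Frobenius weights on the components of a semistable model to prevent jumps from one branch to another.

One reason to consider this question is that $K$ has both local and global features. Another is that the same proof applies to function fields of $p$-adic curves. Through these we reach Grothendieck's original setting, and obtain his conjecture for all projective curves with transcendental moduli.

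\subsection*{Organisation of the article}

There are three sections. The first studies Kummer classes on the pieces of a semistable $p$-adic curve. The second proves the following statement, whose terms are defined below.

\begin{theorem}[Theorem \ref{analytic}]
Let $\cX$ be a non-hyperelliptic curve of genus $g\geq3$ over a smooth rigid curve $\cU$, and let $\cT$ be an abelian tower over $\cX$. Suppose that, for every classical point $v$ of $\cU$, some $x_v\in\cX_v(k(v))$ lifts to a $k(v)$-point of $\cT$. Then $v\mapsto x_v$ is an analytic section of $\cX\to\cU$.
\end{theorem}

The third section contains the applications.

\begin{theorem}[Theorem \ref{main}]
Let $K$ be the fraction field of a complete noetherian local domain of dimension $2$ and characteristic $0$ with finite residue field, or the function field of a curve over a $p$-adic field. The section conjecture holds for every smooth projective geometrically connected $K$-curve of genus at least $2$.
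\end{theorem}

\begin{theorem}[Theorem \ref{fg}]
Let $K$ be a finitely generated extension of $\Q$, and let $X$ be a smooth projective geometrically connected $K$-curve of genus at least $2$. If $X_{\overline K}$ cannot be defined over $\overline\Q$, then the section conjecture holds for $X$.
\end{theorem}

\begin{remark}
Sections 1 and 2 do not use \cite{OAI}, whereas the last two theorems rest on it. We prove nothing about the conjecture over number fields, or for affine curves.
\end{remark}

\subsection*{Background and notation}

\noindent\textbf{Fields.} We write $G_L$ for the absolute Galois group of a field $L$. The letter $k$ denotes a $p$-adic field, that is, a finite extension of $\Q_p$. Its ring of integers is $O$, with uniformiser $\pi$, and $C$ is the completion of $\overline k$.

\medskip\noindent\textbf{Sections.} A \emph{curve of genus $g$} over a base is smooth and projective, with geometrically connected fibres. For a curve $X$ of genus at least 2 over a field $L$ of characteristic 0, consider the sequence
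$$1\to\Delta\to\pi_1(X)\to G_L\to1,\qquad\Delta=\pi_1(X_{\overline L}).$$
The \emph{section conjecture for $X$} says that the natural map from $X(L)$ to the set of $\Delta$-conjugacy classes of continuous sections is bijective. The theorem of \cite{OAI} is that this holds whenever $L$ is a $p$-adic field.

Let $s$ be a section, and let $(\Delta_n)$ be a decreasing cofinal sequence of characteristic open subgroups of $\Delta$. The groups $\Delta_n\cdot s(G_L)$ define finite \'etale covers $X_n\to X$. Then $s$ is a section for each $X_n$, and it comes from a point if and only if $\varprojlim X_n(L)\neq\emptyset$; see \cite{Sti}. For $n$ large, $X_n$ is not hyperelliptic. Indeed, a group acting freely on a hyperelliptic curve embeds in $\mathrm{PGL}_2$ and is killed by 2, so it has order at most 4.

\medskip\noindent\textbf{Kummer classes.} For an abelian scheme $J$ over a base $S$ of characteristic 0, put $TJ=\prod_\ell T_\ell J$ and $V_\ell J=T_\ell J\otimes\Q$. Let $\kappa:J(S)\to H^1(S,TJ)$ be the Kummer map. If $S=\Spec k$, then $\kappa$ is injective, the kernel of $J(k)\to H^1(k,V_pJ)$ is the torsion subgroup, and $(V_\ell J)^{G_k}=0$ for every $\ell$. A $T_\ell J$-torsor is \emph{rationally trivial} if the induced $V_\ell J$-torsor is trivial. This can be tested after a finite extension of the ground field.

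\medskip\noindent\textbf{Abelian towers.} Let $\cX\to S$ be a curve of genus at least 2, with Jacobian $J$. An \emph{abelian tower} is a $TJ$-torsor $\cT=\prod\cT_\ell$ over $\cX$ which, on each geometric fibre, is the pullback of the universal cover of $J$ by an Abel--Jacobi map. A section of $\pi_1(\cX)\to\pi_1(S)$ defines one. For $z,z'\in\cX(S)$ we have
\begin{equation}\label{diff}
[z^*\cT]-[z'^*\cT]=\kappa(z-z').
\end{equation}
Indeed, for the tautological point $z$, the two sides are classes on $\cX$ which agree on geometric fibres and vanish along $z'$.

Suppose that $S$ is a variety or a rigid space over $k$. By (\ref{diff}), above each $v\in S(k)$ there is at most one point $x_v\in\cX(k)$ which lifts to $\cT(k)$. If it exists for all $v$, then \emph{$v\mapsto x_v$ is continuous}: the image of $\cT(k)$ is closed in $\cX(k)$, and $\cX(k)\to S(k)$ is proper.

\medskip\noindent\textbf{Models.} Fix a prime $N\geq3$ other than $p$. The moduli scheme of curves of genus $g$ with level $N$ structure has a projective compactification $\mathfrak M$ over $\Z_p$, carrying a stable curve $\mathfrak X$ which extends the universal curve \cite[2.24]{dJ2}. We use semistable reduction in the following form \cite{BL}: after a finite extension of $k$, every formal model of a smooth affinoid curve is dominated by a strictly semistable one. Cohomology of rigid spaces is pro-\'etale cohomology.

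\subsection*{The fields under study}

We consider fields $K$ of two types, each with an associated Dedekind scheme.
\begin{itemize}
\item[(a)] $K$ is the function field of a smooth projective curve over a $p$-adic field. The Dedekind scheme is this curve.
\item[(b)] $K$ is the fraction field of a complete noetherian local domain $R$ of dimension 2 and characteristic 0, with finite residue field of characteristic $p$. We may assume $R$ normal. The Dedekind scheme is $\Spec R[1/p]$.
\end{itemize}
Both types are stable under finite extension. A nonempty open subset $U$ of the Dedekind scheme has an associated connected smooth rigid curve $U^{\rm an}$, whose classical points are the closed points of $U$. In case (b), $U^{\rm an}$ is open in the generic fibre of $\operatorname{Spf}R$, and the bounded functions on that generic fibre are the elements of $R[1/p]$; see \cite[\S7]{dJ1}.

After a finite extension of the constants, $U^{\rm an}$ is the union of a quasi-compact part and of finitely many \emph{ends}, which are punctured discs or open annuli. This is clear in case (a). In case (b), Epp's theorem \cite{Epp} allows us to assume $R/\pi$ reduced. Then $R$ is finite over some $O[[y]]$, and $K$ is generated by a root of a monic polynomial whose discriminant $d$ is prime to $\pi$. By Weierstrass division by $yd^2$ and Newton's lemma, its coefficients may be taken in $O[y]$. So $R$ is a completed local ring of a normal $O$-curve, and the assertion follows from semistable reduction.

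\section{Kummer classes on a semistable curve}

\subsection{Discs and annuli}

Let $\Lambda$ be $O[[y]]$ or $O[[y,y']]/(yy'-\pi^e)$. Its generic fibre $B$ is an open disc or an open annulus. We suppose given a point $v_0\in B(k)$, and a semi-abelian scheme over $\Lambda$ whose restriction $J$ to $\Lambda[1/p]$ is a principally polarised abelian scheme of dimension $g$.

The formal group $G$ of this semi-abelian scheme is $p$-divisible. We also write $G$ for the sheaf on $B$ defined by its generic fibre, and we put $\widetilde G=\varprojlim_pG$. The logarithm gives an exact sequence
\begin{equation}\label{log}
0\to V_pG\to\widetilde G\to\Lie J\otimes\widehat\cO\to0.
\end{equation}
Let $\delta$ denote its boundary map, as well as the composite of this map with $H^1(B,V_pG)\to H^1(B,V_pJ)$. Then $\delta(\log P)=\kappa(P)$. In particular, $\delta$ is injective over a classical point.

The sheaf $\widetilde G$ depends only on the special fibre of $G$, and does so functorially \cite[Proposition 3.1.3]{SW}. Hence $\widetilde G=\widetilde G_0$, where $G_0$ is the fibre of $G$ at $v_0$, viewed as a constant group over $\Lambda$.

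\begin{lemma}\label{coh}
\begin{itemize}
\item[(i)] We have $H^1(B_C,\widehat\cO)=\Omega^1(B_C)(-1)$, and this group has no nonzero $G_k$-invariants.
\item[(ii)] The map $\operatorname{dlog}$ identifies $H^1(B_C,\Q_p(1))$ with the space $\Omega'$ of forms in $\Omega^1(B_C)$ whose residue lies in $\Q_p$. The same holds for the affine line, compatibly with analytic maps.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The equality follows from \cite[Proposition 3.23]{Sch2}, since $B$ is Stein. For the invariants, apply Tate's theorem $C(-1)^{G_k}=0$ to each Laurent coefficient.

(ii) Exhaust $B_C$ by closed discs or annuli $B_i$, each in the interior of the next. As $\operatorname{Pic}B_i=0$, the group $H^1(B_i,\Z_p(1))$ is the $p$-adic completion of $\cO(B_i)^\times$. A unit on $B_{i+1}$ restricts on $B_i$ to $cy^m(1+h)$, where $c\in C^\times$ and $|h|\leq\varepsilon_i$, for some $\varepsilon_i<1$ independent of the unit. Such elements $1+h$ form a $p$-adically complete group. After tensoring with $\Q$, the logarithm identifies this group with $\cO(B_i)$. In the limit we obtain $\cO(B_C)/C$, together with a summand $\Q_p\log y$ for an annulus. It remains to differentiate.
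\end{proof}

\begin{lemma}\label{cover}
\begin{itemize}
\item[(i)] Evaluation at $v_0$ is a bijection $H^0(B_C,\widetilde G)\to\widetilde G_0(\cO_C)$.
\item[(ii)] If $B$ is a disc, then $H^1(B_C,\widetilde G)^{G_k}=0$. If $B$ is an annulus, every element of this group is the image of $\lambda_*\kappa(y)$ for some $\lambda\in\Hom(\mu_{p^\infty},G)\otimes\Q$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $V_0=V_pG_0$. The sequence (\ref{log}) for $G_0$ has a boundary map
$$\delta_0:\Lie G_0\otimes\cO(B_C)\to V_0(-1)\otimes_{\Q_p}\Omega'.$$
Consider the same map on the affine line, with coordinate $t$. For $l\in\Lie G_0\otimes C$, the class $\delta_0(l\otimes t)$ is invariant under translations. It therefore equals $h(l)\,dt$, for an equivariant $C$-linear map $h:\Lie G_0\otimes C\to V_0(-1)\otimes C$. By functoriality, $\delta_0(l\otimes f)=h(l)\,df$ on $B_C$.

If $h(l)=0$, then $l\otimes t$ is the logarithm of a map from the affine line to the open polydisc $G_0$. Such a map is constant, so $l=0$. Thus $h$ is injective, and the kernel of $\delta_0$ consists of the constants. This proves (i).

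By \cite{Tat}, $V_0(-1)\otimes C\cong C^g\oplus C(-1)^r$ for some $r$. The cokernel of $h$ is therefore $C(-1)^r$, and taking residues gives an exact sequence
$$0\to C(-1)^r\otimes_Cd\cO(B_C)\to\operatorname{Coker}\delta_0\to V_0(-1).$$
The last map is zero for a disc. By Lemma \ref{coh}(i), an invariant class in $H^1(B_C,\widetilde G)$ lies in $\operatorname{Coker}\delta_0$ and is determined by its residue. Tate's full faithfulness theorem and the rigidity of groups of multiplicative type give
$$V_0(-1)^{G_k}=\Hom(\mu_{p^\infty},G_0)\otimes\Q=\Hom(\mu_{p^\infty},G)\otimes\Q.$$
Finally, $\lambda_*\kappa(y)$ has residue $\lambda$.
\end{proof}

\begin{proposition}\label{ball}
Let $c\in H^1(B,V_pJ)$ be a class which vanishes at $v_0$.
\begin{itemize}
\item[(i)] If $B$ is a disc, then $c=\delta(f)$ for an analytic section $f$ of $\Lie J$ with $f(v_0)=0$.
\item[(ii)] If $c$ vanishes on a neighbourhood of $v_0$, then $c=0$.
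\end{itemize}
\end{proposition}

\begin{proof}
Let $G^\mu$ be the multiplicative part of $G$. The Weil pairing vanishes on $V_pG\times V_pG^\mu$. Otherwise, by Tate's theorem, the connected group $G_0$ would have a nonzero map to the \'etale dual of $G_0^\mu$. Counting ranks, we find that $V'=V_pJ/V_pG$ equals $\Hom(V_pG^\mu,\Q_p(1))$. So $V'$ comes from an unramified representation of $G_k$, and Lemma \ref{coh} gives $H^1(B_C,V')^{G_k}=0$.

The image of $c$ in $H^1(B,V')$ is thus constant, and hence zero. So $c$ lifts to a class $\tilde c\in H^1(B,V_pG)$. Since $H^0(B,V')=H^0(v_0,V')$, we may choose $\tilde c$ to vanish at $v_0$.

For an annulus, put $u=y/y(v_0)$. By Lemma \ref{cover}(ii), there is a $\lambda$ such that the $\widetilde G$-torsor induced by $\tilde c-\lambda_*\kappa(u)$ is trivial over $B_C$; for a disc, we omit the second term. This torsor is also trivial at $v_0$. By Lemma \ref{cover}(i), it has a Galois-invariant section over $B_C$, so it is trivial over $B$. Therefore
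$$c=\delta(f)+\lambda_*\kappa(u)$$
for some analytic section $f$ of $\Lie J$, and $f(v_0)=0$. This proves (i).

In case (ii), the injectivity of $\delta$ at classical points gives $f+(\Lie\lambda)\log u=0$ near $v_0$. Suppose that $\lambda\neq0$. Then $\log u$ extends to a meromorphic function on $B$ with differential $dy/y$. This function has no poles, which contradicts the fact that $dy/y$ has residue 1. Hence $\lambda=0$ and $f=0$.
\end{proof}

\begin{remark}
Part (i) is close to the results of Shimizu \cite{Shi} and of Guo and Yang \cite{GY} on de Rham and crystalline local systems. The direct computation has the advantage of also giving (ii) on an annulus.
\end{remark}

\subsection{Components of the special fibre}

Let $L$ be a complete discretely valued field of characteristic 0 whose residue field $F$ is a global field of characteristic $p$. Let $I\subset G_L$ be the inertia group. For a place $a$ of $F$, let $D_a\subset G_L$ be the preimage of a decomposition group at $a$.

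Let $J$ be an abelian variety over $L$ with a semi-abelian model $\cG$. The special fibre $\overline\cG$ is an extension of an abelian variety $A$ by a torus $Q$. The group $\cG(\cO_{L^{\rm ur}})$ has finite index in $J(L^{\rm ur})$. The kernel of its reduction map has no prime-to-$p$ torsion and no nonzero infinitely $p$-divisible element. Hence, for every prime $\ell$ including $p$, reduction gives an injection
\begin{equation}\label{red}
W:=(V_\ell J)^I\hookrightarrow V_\ell\big(\overline\cG(F^{\rm sep})\big).
\end{equation}
We note two consequences.
\begin{itemize}
\item We have $(V_\ell J)^{D_a}=0$ for all $a$, because a semi-abelian variety over a local field has finite torsion.
\item Let $W_2\subset W$ be the part which maps into the torus. At almost every place, Frobenius has Weil numbers of weight 2 as eigenvalues on $W_2$, and of weight 1 on $W/W_2$.
\end{itemize}

\begin{lemma}\label{torsion}
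A point $P\in J(L)$ whose Kummer class vanishes in $H^1(I,V_pJ)$ is a torsion point.
\end{lemma}

\begin{proof}
We replace $P$ by multiples freely. We may assume that $P=P_0$, where $P_n\in\cG(\cO_{L^{\rm ur}})$ and $pP_{n+1}=P_n$. By R\"ossler's theorem \cite{Ros}, the group $\bigcap_np^nA(F^{\rm sep})$ is torsion. So we may assume that $P$ maps to 0 in $A(F)$.

The images of the $P_n$ then define an element of $V_p(A(F^{\rm sep}))$, which is Galois-invariant modulo the image of $W$. By weights, this element lies in the image of $W$. After multiplying $(P_n)$ by an integer and subtracting an element of $(T_pJ)^I$, we may thus assume that all the $P_n$ reduce into $Q(F^{\rm sep})$.

An element of $(F^{\rm sep})^\times$ which is a $p^n$-th power for all $n$ is a root of unity. So we may assume that $P$ reduces to 0. Since $Q(F^{\rm sep})$ has no $p$-torsion, every $P_n$ then reduces to 0. Hence $P=0$.
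\end{proof}

\begin{lemma}\label{cheb}
Let $\ell$ be any prime, and let $\cP$ be a $T_\ell J$-torsor over $L$. If $D_a$ fixes a point of $\cP$ for almost all $a$, then $\cP$ is rationally trivial.
\end{lemma}

\begin{proof}
The set $\cP^I$ is a torsor under a lattice of $W$. The group $G_F$ acts on it through a compact $\ell$-adic Lie group $\Gamma$ of affine transformations. By Chebotarev's theorem and compactness, every element of $\Gamma$ has a fixed point.

Choose a Frobenius element with the weights described above, and take its fixed point as origin. The algebra $\Lie\Gamma\subset\operatorname{End}(W)\oplus W$ is the sum of its parts of weights 0, 1 and 2. Let $(\alpha,b)$ belong to one of these parts. We claim that $b=0$.
\begin{itemize}
\item In weight 0, this holds because $W$ has no part of weight 0.
\item In weight 2 we have $\alpha=0$. Small exponentials of $(\alpha,b)$ are translations which have a fixed point, so $b=0$.
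\item In weight 1, $\alpha$ maps $W$ into $W_2$. The same argument on $W/W_2$ gives $b\in W_2$. As $b$ has weight 1, it is zero.
\end{itemize}
So an open subgroup of $\Gamma$ fixes the origin. The barycentre of the orbit of the origin is fixed by $\Gamma$.
\end{proof}

\section{From fibrewise points to analytic sections}

\begin{theorem}\label{analytic}
Let $\cU$ be a smooth rigid curve over $k$. Let $\cX\to\cU$ be a curve of genus $g\geq3$ with non-hyperelliptic fibres, and let $\cT$ be an abelian tower over $\cX$. Suppose that, for every classical point $v$, some $x_v\in\cX_v(k(v))$ lifts to a $k(v)$-point of $\cT$. Then $\cX\to\cU$ has a unique analytic section $z$ such that $z(v)=x_v$ for all $v$.
\end{theorem}

Uniqueness is clear. It allows us to glue sections, and to descend them along finite Galois covers, possibly ramified. So in this section we assume that $\cU$ is a geometrically connected affinoid, and we replace it by finite covers whenever convenient. In particular we assume that $\cX$ has a level $N$ structure, and that $\cU$ has a strictly semistable model which maps to $\mathfrak M$. The Jacobian $J$ then extends to a semi-abelian scheme over each completed local ring of the model.

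\subsection{Local branches}

A \emph{branch} is a section $x$ of $\cX$ over a closed disc in $\cU_{k'}$, for some finite extension $k'/k$, such that $x^*\cT_p$ is rationally trivial.

\begin{lemma}\label{branch}
Every point $x_v$ lies on a branch.
\end{lemma}

\begin{proof}
We may assume that $v\in\cU(k)$. Choose any section $z$ through $x_v$ over a small open disc. By Proposition \ref{ball}(i), the class of $z^*\cT_p$ with coefficients in $V_pJ$ is $\delta(f)$, where $f(v)=0$. On a smaller closed disc $D$, the section $P=\exp f$ of $J$ is defined, and $\delta(f)=\kappa(P)$.

By (\ref{diff}), the point $z(w)-x_w-P(w)$ is torsion for every $w\in D(k)$. It depends continuously on $w$ and vanishes at $v$. It therefore vanishes for all $w\in D(k)$ close to $v$. So the section $x=z-P$ of $\operatorname{Pic}^1_{\cX/\cU}$ lies in $\cX$ at infinitely many points of $D$, and hence everywhere on $D$. By (\ref{diff}) it is a branch.
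\end{proof}

\subsection{The differential equation of the branches}

We use the theorem of Liu and Zhu \cite{LZ}. Consider a $p$-adic local system on a geometrically connected smooth rigid variety, and suppose that it is de Rham at one classical point. Then it is de Rham in the sense of \cite{Sch1}. The associated filtered bundle with integrable connection, denoted $D_{\rm dR}$, has the same rank, and its formation commutes with pullback.

Let $\mathbb E$ be the local system of $\Q_p$-valued affine functions on $\cT_p$. It is an extension of $(V_pJ)^\vee$ by $\Q_p$ on $\cX$. It splits at the points $x_v$, so it is de Rham. Put $\cE=D_{\rm dR}(\mathbb E)$ and $\cH=D_{\rm dR}((V_pJ)^\vee)$. We obtain a strict exact sequence
$$0\to\cO_\cX\to\cE\to\cH\otimes\cO_\cX\to0.$$
Here $\cH$ has rank $2g$, the subbundle $\Fil^1\cH$ has rank $g$, and $\Fil^1\cO_\cX=0$.

A section $h$ of $\Fil^1\cH$ therefore has a unique lift to $\Fil^1\cE$. The derivative of this lift along the fibres is a regular relative 1-form $\omega_h$. \emph{The map $h\mapsto\omega_h$ is an isomorphism onto the bundle of regular forms on the fibres.} To see this, note that $H^0(\cX_{v,\overline k},\mathbb E)=\Q_p$. By the comparison theorem \cite[Theorem 8.4]{Sch1}, the only horizontal sections of $\cE$ on $\cX_v$ are the constants. So the map is injective at every classical point $v$, and the ranks agree.

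Let $M$ be the fraction field of $\cO(\cU)$. Let $\partial$ be the derivation of $M$ given by a nonzero vector field. By GAGA, the objects above define a curve $X$ over $M$, a bundle on $X$ and an $M$-vector space; we keep the letters $\cE$ and $\cH$ for the last two. We call \emph{solution} a triple $(E,x,r)$ where:
\begin{itemize}
\item $(E,\partial)$ is a differential field extension of $M$, and $x\in X(E)$;
\item $r:x^*\cE\to E$ is a horizontal linear form, with $r(1)=1$ and $r(\Fil^1)=0$.
\end{itemize}
A branch $x$ splits $x^*\mathbb E$, so it gives a solution in the field of meromorphic functions on its disc. We call a solution \emph{constant} if $\cX$ is a product $X_0\times\cU$ and $\partial$ kills the coordinates of $x$ on $X_0$.

The proof of the next lemma combines the elimination in Manin's proof of the Mordell conjecture \cite{Man} with an argument in the style of \cite{Bui} and \cite{PZ}.

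\begin{lemma}\label{manin}
A solution which lies over the generic point of $X$ is constant.
\end{lemma}

\begin{proof}
We have $M(X)\subset E$. Choose $t\in M(X)$ transcendental over $M$. Let $\partial_0$ be the extension of $\partial|_M$ to $M(X)$ which kills $t$. Then $\partial=\partial_0+t'\partial_t$ on $M(X)$, where $t'=\partial t$. Let $\nabla_0$ and $\nabla_t$ be the corresponding operators on rational sections of $\cE$; they commute. Put
$$\psi(e)=d(r(e))-r(\nabla_te)\,dt\in\Omega_{E/M}.$$
The map $\psi$ is $M(X)$-linear and kills 1, so it induces a map $\psi:\cH\to\Omega_{E/M}$.

Let $\partial$ act on $\Omega_{E/M}$ by $\partial(a\,db)=\partial a\,db+a\,d(\partial b)$. Horizontality means that $\partial r(e)=r(\nabla_0e)+t'r(\nabla_te)$. Substituting, we get $\partial\psi(e)=\psi(\nabla_0e)+t'\psi(\nabla_te)$. Hence $\partial\psi(h)=\psi(\nabla h)$ for $h\in\cH$, where $\nabla=\nabla_\partial$. For $h\in\Fil^1\cH$, we have $\psi(h)=-\omega_h=f_h\,dt$ with $f_h\in M(X)$.

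\emph{We claim that $dt'\in E\,dt$.} Put $H_1=\Fil^1\cH$ and $H_{i+1}=H_i+\nabla H_i$. The operator $\nabla$ induces linear surjections $H_1\to H_2/H_1\to H_3/H_2$. The last two spaces have total dimension at most $g$. So the kernel of the composite has dimension at least $g/2>1$. Choose independent elements $h_1,h_2$ of this kernel, and write $\nabla^2h_i=\nabla a_i+b_i$ with $a_i,b_i\in H_1$. Applying $\psi$ gives
$$(2\partial f_{h_i}-f_{a_i})\,dt'+f_{h_i}\,dt''\equiv0\pmod{E\,dt}.$$
Suppose that $dt'\notin E\,dt$. Eliminating $dt''$ shows that $\partial(f_{h_1}/f_{h_2})\in M(X)$. Since $f_{h_1}/f_{h_2}\notin M$, this gives $t'\in M(X)$. Then $dt'\in E\,dt$, a contradiction.

It follows that $t'$ is algebraic over $M(X)$, and that the line $E\,dt$ is stable under $\partial$. Choose a basis of the $\nabla$-stable space $\bigcup H_i$, and write its images under $\psi$ as $f_j\,dt$. The $f_j$ are algebraic over $M(X)$ and satisfy
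$$\partial f_j+\frac{dt'}{dt}f_j\in\sum_lMf_l.$$
So for $f_i\neq0$, the $M$-algebra generated by the quotients $f_j/f_i$ is stable under $\partial$. These algebras are the charts of a projective curve over $M$. Let $Y$ be its normalisation.

A derivation of a noetherian domain containing $\Q$ preserves its normalisation \cite{Sei}. So $\partial$ preserves $\cO_Y$. Since $X$ is not hyperelliptic, the quotients of its regular forms generate $M(X)$, and we get a finite map $\varphi:Y\to X$. The operator $(\deg\varphi)^{-1}\operatorname{Tr}\circ\,\partial$ is a derivation of $\cO_X$ which extends $\partial|_M$. Its difference with $\partial$ is a section of $\varphi^*T_X$, which has negative degree. Thus $\partial$ itself preserves $\cO_X$.

The Kodaira--Spencer class of $\cX$ therefore vanishes. Because of the level structure, $\cX$ is a product $X_0\times\cU$. As $H^0(X,T_X)=0$, the derivation $\partial$ of $\cO_X$ is the one given by this product structure.
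\end{proof}

\begin{proposition}\label{extend}
After replacing $\cU$ by a finite cover, every branch defined over $k'$ extends to a section of $\cX$ over $\cU_{k'}$.
\end{proposition}

\begin{proof}
Suppose that non-constant solutions lie over infinitely many closed points of $X$. An ultraproduct of such solutions is a non-constant solution over the generic point, contrary to Lemma \ref{manin}. So the non-constant solutions lie over finitely many closed points. Normalise $\cU$ in a finite Galois extension of $M$ which splits these points. By properness they become sections. A constant branch extends in the obvious way.
\end{proof}

\subsection{Proof of Theorem \ref{analytic}}

We assume the conclusion of Proposition \ref{extend}, and we choose a strictly semistable model as above. For a closed point $a$ of its special fibre, let $\Lambda_a$ be the completed local ring, and put $S_a=\Spec\Lambda_a[1/p]$. An analytic section of a finite \'etale cover of $S_a$ is given by bounded functions, so it is algebraic. Rational triviality over $S_a$ can therefore be tested on the formal fibre of $a$.

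Each component of the special fibre defines a completion $L$ of $M$, of the kind studied in \S1.2. If $a$ lies on this component, let $L_a$ be the corresponding completion of the fraction field of $\Lambda_a$. The extension $L_a/L$ has ramification index 1, and its residue field is the completion of $F$ at $a$. So the image of $G_{L_a}$ in $G_L$ is $D_a$. For a classical point $v$ specialising to $a$, we have maps
\begin{equation}\label{chain}
\Spec k(v)\longrightarrow S_a\longleftarrow\Spec L_a\longrightarrow\Spec L.
\end{equation}

\medskip\noindent\textbf{A. Finitely many sections suffice.} Let $v\in\cU(\overline k)$. By Lemma \ref{branch} and Proposition \ref{extend}, over some finite extension of $k$ there is a global section $z_v$ through $x_v$ such that $z_v^*\cT_p$ is rationally trivial near $v$. By Proposition \ref{ball}(ii), this torsor is rationally trivial on the whole formal fibre containing $v$. By (\ref{chain}), it is rationally trivial on the inertia group of every component through the specialisation of $v$.

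If $v$ and $w$ specialise to the same component, then (\ref{diff}) and Lemma \ref{torsion} show that $z_v-z_w$ is torsion. As the special fibre is connected, this holds for all $v$ and $w$. By Raynaud's theorem \cite{Ray}, a curve of genus at least 2 in its Jacobian contains only finitely many torsion points. So there are only finitely many distinct sections $z_v$.

Enlarge $k$ so that they are all defined over $k$, and so that there is a point $v_0\in\cU(k)$. Blow up the nodes of the model to make it regular. Put $z=z_{v_0}$, and choose $m\geq1$ which kills all the differences $z-z_v$.

\medskip\noindent\textbf{B. Rational triviality at every prime.} Fix a prime $\ell$ and put $\cP=z^*\cT_\ell$. Let $\cP'\supset\cP$ be the induced torsor under $m^{-1}T_\ell J$. By (\ref{diff}), $\cP'$ is trivial at every classical point.

If $\ell=p$, then $\cP$ is rationally trivial over every $S_a$, by step A.

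If $\ell\neq p$, the inertia groups of the components act unipotently on $\cP$. So $\pi_1(S_a)$ acts through its tame quotient, which is described by Abhyankar's lemma. The group $G_{L_a}$ maps onto this quotient. If $a$ is a smooth point, so does the Galois group of a classical point with residue field unramified over $k$ and of minimal degree. Hence $\cP$ is rationally trivial over $S_a$ for every smooth point $a$.

In both cases, let $a$ be a smooth point. Since $(V_\ell J)^{G_{k(v)}}=0$, the rational section over $S_a$ agrees with the section of $\cP'$ at any classical point $v$. So $\cP'$ is trivial over $S_a$. By Lemma \ref{cheb}, $\cP$ is rationally trivial over each field $L$. When $\ell\neq p$, the surjectivity of $G_{L_a}$ onto the tame quotient now gives rational triviality over $S_a$ at the nodes too.

\medskip\noindent\textbf{C. Conclusion.} Over each of the four schemes in (\ref{chain}), the $V_\ell J$-torsor induced by $\cP$ has a section. This section is unique, because $V_\ell J$ has no invariants under $G_{k(v)}$ or $D_a$. So if it lies in $\cP$ over one of the four schemes, it does so over all of them.

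It lies in $\cP$ at $v_0$, since $z(v_0)=x_{v_0}$. By connectedness of the special fibre, $\cP$ is trivial at every classical point $v$. This holds for all $\ell$. Hence $\kappa(z(v)-x_v)=0$, and so $z(v)=x_v$.\qed

\section{Arithmetic applications}

From now on we use the $p$-adic section conjecture \cite{OAI}.

\subsection{Sections are unramified}

\begin{lemma}\label{inertia}
Let $Y$ be a curve of genus at least $2$ over $k$. Every continuous homomorphism $\phi:\widehat\Z(1)\rtimes G_k\to\pi_1(Y)$ over $G_k$ is trivial on $\widehat\Z(1)$.
\end{lemma}

\begin{proof}
Suppose not. Choose a characteristic open subgroup $\Delta'$ of $\pi_1(Y_{\overline k})$ which does not contain $\phi(\widehat\Z(1))$. Replace $Y$ by the cover corresponding to $\Delta'\cdot\operatorname{Im}\phi$, and let $J$ be its Jacobian. Then $\phi$ induces a nonzero equivariant map $\iota:\widehat\Z(1)\to TJ$. Choose $\ell$ such that its $\ell$-component is nonzero.

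For a finite extension $k'/k$, each class $b\in H^1(k',\widehat\Z(1))$ defines a section over $k'$, and hence a point $y_b\in Y(k')$. Up to sign, $\kappa(y_b-y_0)=\iota_*b$. Let $b$ range over the classes which come from $H^0(k',\Q_\ell/\Z_\ell(1))$, and let $k'$ grow. We find that the curve $Y-y_0\subset J$ contains the infinite group $\iota(\Q_\ell/\Z_\ell(1))$. It is then an algebraic group, which is impossible in genus at least 2.
\end{proof}

\begin{proposition}\label{unram}
Let $S$ be a nonempty open subset of the Dedekind scheme of a field of type {\rm(a)} or {\rm(b)}, or a connected smooth variety over $\Q$. Let $\cX\to S$ be a curve of genus at least $2$. Every section for the generic fibre comes from a section of $\pi_1(\cX)\to\pi_1(S)$.
\end{proposition}

\begin{proof}
Let $K$ be the function field of $S$. Since $\Delta$ has trivial centre, we have $\pi_1(\cX_K)=\pi_1(\cX)\times_{\pi_1(S)}G_K$. By purity, it suffices to show that $G_K\to\pi_1(\cX)$ kills the inertia group at each point $v$ of codimension 1. On the decomposition group $\widehat\Z(1)\rtimes G_{k(v)}$, this map factors through $\pi_1(\cX_v)$. The field $k(v)$ embeds in a $p$-adic field, so Lemma \ref{inertia} applies.
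\end{proof}

\subsection{Algebraisation}

The next proposition is a relative form of the non-archimedean Picard theorem; compare \cite[\S4.5]{Ber}.

\begin{proposition}\label{alg}
Let $K$ be of type {\rm(a)} or {\rm(b)}, let $U$ be a nonempty open subset of its Dedekind scheme, and let $\cX\to U$ be a curve of genus at least $2$. Every analytic section $z$ over $U^{\rm an}$ comes from a point of $\cX(K)$.
\end{proposition}

\begin{proof}
By Galois descent we may extend $K$. So we assume that $\cX$ has a level $N$ structure, and that the ends of $U^{\rm an}$ are punctured discs or annuli.

Consider a nonzero quotient of bounded functions on an end with coordinate $y$. As $k$ is discretely valued, after shrinking the end it has the form $cy^j(1+h)$ with $|h|<1$. Applying this to the coordinates of the map $U\to\mathfrak M$, we may assume that each end specialises to a single closed point $b$ of $\mathfrak M$.

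\emph{We claim that on such an end, $z$ specialises to a single point of the stable curve $\mathfrak X_b$.} Take a closed annulus in the end. After extending $k$, choose a semistable model of it on which $z$ extends to a map to $\mathfrak X$. The special fibre is a tree of rational curves, exactly two of which are not proper. It suffices to show that the proper components are contracted, since the annulus can be enlarged.

Suppose not. Among the proper components which are not contracted, choose one, $Z$, farthest from the chain joining the two non-proper components. It maps onto a rational component of $\mathfrak X_b$. By stability, at least three points of $Z$ map to nodes. At most two of them lead towards the non-proper components. So one of them is either a smooth point of the special fibre, or the root of a subtree which is contracted.

The classical points specialising to this point or subtree form an open disc, with ring $O[[u]]$. The section $z$ maps this disc into the formal fibre of a node $\xi\eta=\rho$, where $\rho$ is a function on the base. Since $\cX$ is smooth, $\rho$ has no zero on the disc. Hence each of $z^*\xi$ and $z^*\eta$ is a unit times a power of $\pi$. Neither is a unit, so both vanish modulo $\pi$. Thus $Z$ is contracted, a contradiction. The claim follows.

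Embed $\mathfrak X$ in a projective space, and let $f$ be a quotient of two homogeneous coordinates of $z$. It is a meromorphic function on $U^{\rm an}$. By the claim, it is a quotient of bounded functions on each end. So $f$ is meromorphic at the punctures, has finitely many poles, and is bounded far enough along each annular end. In case (a), this gives $f\in K$. In case (b), the product of $f$ with a suitable nonzero element of $R$ is holomorphic and bounded, so again $f\in K$.
\end{proof}

\subsection{Local domains and $p$-adic function fields}

\begin{theorem}\label{main}
Let $K$ be of type {\rm(a)} or {\rm(b)}. The section conjecture holds for every curve $X$ of genus at least $2$ over $K$.
\end{theorem}

\begin{proof}
Extend $X$ to a curve $\cX\to U$. Two distinct $K$-points remain distinct at some closed point of $U$, so their sections are not conjugate.

Now let $s$ be a section. By Proposition \ref{unram}, it is defined over $\pi_1(U)$. So the covers $X_n$ extend to finite \'etale covers $\cX_n$ of $\cX$, and $s$ defines an abelian tower over each of them. At each closed point $v$, the $p$-adic section conjecture gives a compatible system of points $x_{n,v}\in\cX_{n,v}(k(v))$. These points lift to the abelian towers.

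For $n$ large, Theorem \ref{analytic} shows that $v\mapsto x_{n,v}$ is analytic on $U^{\rm an}$. By Proposition \ref{alg}, it comes from a point $x_n\in X_n(K)$. The points $x_n$ are compatible, because their specialisations are. Hence $\varprojlim X_n(K)\neq\emptyset$.
\end{proof}

\subsection{Finitely generated fields}

We need two further results.
\begin{itemize}
\item (Manin \cite{Man}, Grauert \cite{Gra}.) Consider a curve of genus at least 2 over a function field in one variable over an algebraically closed field of characteristic 0. If it is not isotrivial, it has finitely many rational points.
\item (Stoll \cite[Theorem 8.2]{Sto}.) Let $Y$ be a curve of genus at least 1 over a number field, and let $Z\subset Y$ be a finite subscheme. An adelic point of $Y$ which survives all finite abelian descent, and which lies in $Z$ at every finite place, comes from a rational point of $Z$.
\end{itemize}
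The passage from local to global points by finite descent follows \cite{HS}. It is also the way in which \cite{OAI} obtains cases over number fields.

\begin{theorem}\label{fg}
Let $K$ be finitely generated over $\Q$. Let $X$ be a curve of genus at least $2$ over $K$ such that $X_{\overline K}$ cannot be defined over $\overline\Q$. Then the section conjecture holds for $X$.
\end{theorem}

\begin{proof}
Injectivity is the classical consequence of the Mordell--Weil theorem. Let $s$ be a section. By injectivity, $\varprojlim X_n(K(\sqrt{-1}))$ has at most one point, and such a point is then defined over $K$. We may therefore assume that $\sqrt{-1}\in K$.

By the theorem of de Franchis and Severi, no $X_n$ can be defined over $\overline\Q$. It thus suffices to prove that, under the hypotheses of the theorem, the existence of a section makes $X(K)$ finite and nonempty. This will apply to every $X_n$, and give $\varprojlim X_n(K)\neq\emptyset$.

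Choose a transcendence basis $t_1,\dots,t_r$ of $K$ in which $t_r$ is a coordinate of the moduli point of $X$. Let $K_0$ be the algebraic closure of $\Q(t_1,\dots,t_{r-1})$ in $K$. Then $X$ is not isotrivial relative to $K_0$. So $X(K\overline K_0)$ is finite, and it defines a finite closed subscheme $Z\subset X$. In particular $X(K)$ is finite. For any algebraically closed extension $\Omega$ of $\overline K_0$, the set of points of $X$ over the fraction field of $K\otimes_{K_0}\Omega$ is finite and stable under $\operatorname{Aut}(\Omega/\overline K_0)$. These points therefore all lie in $Z$.

Spread $K/K_0$ out to a smooth morphism $S\to S_0$ of smooth $\Q$-varieties, whose fibres are geometrically connected curves. We may assume that $X$ extends to a curve $\cX\to S$, and that $Z$ extends to a closed subscheme $\mathcal Z\subset\cX$ which is finite \'etale over $S$. By Proposition \ref{unram}, $s$ is defined over $\pi_1(S)$. For every prime $p$, every $p$-adic field $k$ and every $w\in S(k)$, it determines a point $x_w\in\cX_w(k)$.

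Suppose that $w$ lies over the generic point of $S_0$. Apply Theorem \ref{main} to the function field of the $k$-curve which is the fibre of $S\to S_0$ through $w$. The resulting rational point lies in $Z$, and it specialises to $x_w$. So $x_w\in\mathcal Z(k)$. Such points $w$ are dense in $S(k)$ by Baire's theorem, and $w\mapsto x_w$ is continuous. Hence $x_w\in\mathcal Z(k)$ for all $w\in S(k)$.

Now let $w$ be a closed point of $S$. Its residue field is a totally imaginary number field. The localisations of the section $s_w$ give an adelic point of $\cX_w$, which lies in $\mathcal Z_w$ at all finite places. This point survives every torsor under a finite group scheme, since it lifts to the twist by the class which $s_w$ defines. By Stoll's theorem, $\mathcal Z_w$ has a point rational over the residue field of $w$.

Finally, by Hilbert's irreducibility theorem we can choose $w$ so that every connected component of $\mathcal Z$ has a connected fibre over $w$. One of these components then has degree 1 over $S$. Thus $X(K)\neq\emptyset$.
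\end{proof}

\begin{thebibliography}{LLSS}
\bibitem[Ber]{Ber} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.
\bibitem[BL]{BL} S. Bosch, W. L\"utkebohmert, Stable reduction and uniformization of abelian varieties I, \emph{Math. Ann.} 270 (1985).
\bibitem[Bre]{Bre} G. Bresciani, On the section conjecture over fields of finite type, arXiv.
\bibitem[Bui]{Bui} A. Buium, Intersections in jet spaces and a conjecture of S. Lang, \emph{Ann. of Math.} 136 (1992).
\bibitem[dJ1]{dJ1} A. J. de Jong, Crystalline Dieudonn\'e module theory via formal and rigid geometry, \emph{Publ. Math. IH\'ES} 82 (1995).
\bibitem[dJ2]{dJ2} A. J. de Jong, Smoothness, semi-stability and alterations, \emph{Publ. Math. IH\'ES} 83 (1996).
\bibitem[Epp]{Epp} H. Epp, Eliminating wild ramification, \emph{Invent. Math.} 19 (1973).
\bibitem[Gra]{Gra} H. Grauert, Mordells Vermutung \"uber rationale Punkte auf algebraischen Kurven und Funktionenk\"orper, \emph{Publ. Math. IH\'ES} 25 (1965).
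\bibitem[GY]{GY} H. Guo, Z. Yang, Pointwise criteria of $p$-adic local systems, arXiv, 2024.
\bibitem[Hai]{Hai} R. Hain, Rational points of universal curves, \emph{J. Amer. Math. Soc.} 24 (2011).
\bibitem[HS]{HS} D. Harari, J. Stix, Finite descent obstruction and fundamental groups, in \emph{The arithmetic of fundamental groups}, Springer, 2012.
\bibitem[Koe]{Koe} J. Koenigsmann, On the `section conjecture' in anabelian geometry, \emph{J. reine angew. Math.} 588 (2005).
\bibitem[LLSS]{LLSS} W. Li, D. Litt, N. Salter, P. Srinivasan, Surface bundles and the section conjecture, \emph{Math. Ann.} 386 (2023).
\bibitem[LZ]{LZ} R. Liu, X. Zhu, Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems, \emph{Invent. Math.} 207 (2017).
\bibitem[Man]{Man} Yu. Manin, Rational points of algebraic curves over function fields, \emph{Izv. Akad. Nauk SSSR} 27 (1963).
\bibitem[Moc]{Moc} S. Mochizuki, The local pro-$p$ anabelian geometry of curves, \emph{Invent. Math.} 138 (1999).
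\bibitem[OAI]{OAI} OpenAI, The $p$-adic section conjecture, preprint, September 2026, github.com/openai/math.
\bibitem[PS]{PS} F. Pop, J. Stix, Arithmetic in the fundamental group of a $p$-adic curve, \emph{J. reine angew. Math.} 725 (2017).
\bibitem[PZ]{PZ} A. Pillay, M. Ziegler, Jet spaces of varieties over differential and difference fields, \emph{Selecta Math.} 9 (2003).
\bibitem[Ray]{Ray} M. Raynaud, Courbes sur une vari\'et\'e ab\'elienne et points de torsion, \emph{Invent. Math.} 71 (1983).
\bibitem[R\"os]{Ros} D. R\"ossler, Infinitely $p$-divisible points on abelian varieties defined over function fields of characteristic $p>0$, \emph{Notre Dame J. Form. Log.} 54 (2013).
\bibitem[Sa\"i]{Sai} M. Sa\"idi, On the section conjecture over function fields and finitely generated fields, \emph{Publ. RIMS} 52 (2016).
\bibitem[Sch1]{Sch1} P. Scholze, $p$-adic Hodge theory for rigid-analytic varieties, \emph{Forum Math. Pi} 1 (2013).
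\bibitem[Sch2]{Sch2} P. Scholze, Perfectoid spaces: a survey, in \emph{Current developments in mathematics 2012}.
\bibitem[Sei]{Sei} A. Seidenberg, Derivations and integral closure, \emph{Pacific J. Math.} 16 (1966).
\bibitem[Shi]{Shi} K. Shimizu, A $p$-adic monodromy theorem for de Rham local systems, \emph{Compos. Math.} 158 (2022).
\bibitem[Sti]{Sti} J. Stix, \emph{Rational points and arithmetic of fundamental groups}, Lecture Notes in Math. 2054, Springer, 2013.
\bibitem[Sto]{Sto} M. Stoll, Finite descent obstructions and rational points on curves, \emph{Algebra Number Theory} 1 (2007).
\bibitem[SW]{SW} P. Scholze, J. Weinstein, Moduli of $p$-divisible groups, \emph{Camb. J. Math.} 1 (2013).
\bibitem[Tat]{Tat} J. Tate, $p$-divisible groups, in \emph{Proceedings of a conference on local fields}, Springer, 1967.
\end{thebibliography}

\end{document}
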